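\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\inn}{{\rm in}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf The sharp interface limit of the\\ Euler-Korteweg equations on $\T^d$}
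\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Euler-Korteweg system on $\T^d$ with a non monotone pressure and capillarity of size $\e^2$. We prove that a smooth irrotational liquid-vapor flow, whose phase boundary is subsonic, conserves energy and is crossed by the fluid, is the limit of smooth Euler-Korteweg flows on its whole interval of existence. The dimension is arbitrary, and no smallness or symmetry is assumed.
\end{abstract}

\section{Introduction}

This paper is devoted to the limit $\e\to0$ in the irrotational Euler-Korteweg (EK) system
\begin{equation}\label{EK}
\begin{cases}
\pa_t\rho+\dv(\rho\nabla\phi)=0\\
\pa_t\phi+\frac12|\nabla\phi|^2+g(\rho)=\e^2\big(K(\rho)\Delta\rho+\frac12K'(\rho)|\nabla\rho|^2\big),
\end{cases}
\qquad x\in\T^d,\quad d\ge1.
\end{equation}
Here $\rho>0$ is the density and $\nabla\phi$ the velocity. The functions $g$ and $K$ are smooth on $(0,\infty)$, and $K>0$. We write $g=F'$ and call $P:=\rho g-F$ the pressure.

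When $g$ is not monotone, \eqref{EK} is the model of van der Waals and Korteweg \cite{K} for a fluid with a liquid and a vapor phase, separated by a layer of width $\e$. One expects that, as $\e\to0$, the layer becomes a moving hypersurface separating two solutions of the Euler equations. The jump conditions should be those satisfied by the planar traveling waves of \eqref{EK}, as in the admissibility criterion of Slemrod \cite{S}.

Both sides of this limit have been studied. For fixed $\e$, local well posedness was proved by Benzoni-Gavage, Danchin and Descombes \cite{BDD} on $\R^d$, and by Berti, Maspero and Murgante \cite{BMM} on $\T^d$. For planar diffuse interfaces and their stability in dimension one we refer to \cite{BDDJ,Au,GKT}. Benzoni-Gavage \cite{B} showed that planar sharp interfaces are only weakly stable in several dimensions, because they carry surface waves. Coulombel and Secchi \cite{CS} constructed curved ones by a Nash-Moser scheme.

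Less is known about the limit itself. The results of \cite{BC,GLT} on vanishing capillarity concern smooth limit flows with a single phase. For flows with two phases there are formal expansions, see \cite{DGKR}. The convergence theorems for viscous shocks \cite{GX,GMWZ} and for phase field models \cite{dMS,ABC,AL} rely on dissipation, and \eqref{EK} has none. To our knowledge, convergence to a phase boundary separating non constant flows has not been proved for \eqref{EK}, even for $d=1$.

\smallskip

We prove this convergence in every dimension. Let $\Gamma(t)$, $t\in[0,T]$, be a smooth family of compact embedded hypersurfaces, each being the common boundary of two disjoint open sets $\Omega_\pm(t)$ which fill the rest of $\T^d$. Let $n$ be the unit normal pointing into $\Omega_+$ and $\sigma$ the normal speed. The limit problem is
\begin{gather}
\pa_t\rho^0+\dv(\rho^0\nabla\phi^0)=0,\qquad \pa_t\phi^0+\tfrac12|\nabla\phi^0|^2+g(\rho^0)=0\qquad\text{in }\Omega_\pm,\label{Euler}\\
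[\phi^0]=0,\qquad \rho_+(\pa_n\phi^0_+-\sigma)=\rho_-(\pa_n\phi^0_--\sigma)=:j,\qquad \big[P(\rho^0)+j^2/\rho^0\big]=0\qquad\text{on }\Gamma,\label{RH}
\end{gather}
where $\rho_\pm$ are the traces of $\rho^0$ and $[a]:=a_+-a_-$. Surface tension is of size $\e$ and does not appear. Set
\[
F_j(s):=F(s)-\frac{j^2}{2s}.
\]
Differentiating $[\phi^0]=0$ along $\Gamma$ and using \eqref{Euler} we get $[F_j'(\rho^0)]=0$, which expresses the conservation of energy. Since $sF_j'-F_j=P+j^2/s$, the graph of $F_j$ has the same tangent line at $\rho_-$ and at $\rho_+$.

\begin{definition}{\bf (Admissible flow)}
A solution of \eqref{Euler}-\eqref{RH} on $[0,T]$, with $\rho^0>0$ and smooth up to $\Gamma$ on each side, is \emph{admissible} if
\begin{itemize}
\item[(H1)] $g'(\rho^0)>0$ in $\overline\Omega_\pm$;
\item[(H2)] the mass flux $j$ does not vanish on $\Gamma$;
\item[(H3)] at each point of $\Gamma$ one has $\rho_+\ne\rho_-$ and $F_j''(\rho_\pm)>0$, and $F_j$ lies strictly above the common tangent between $\rho_-$ and $\rho_+$.
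\end{itemize}
\end{definition}

The inequalities $F_j''(\rho_\pm)>0$ say that the interface is subsonic. By (H3), at each point $(t,y)$ of $\Gamma$ the equation
\begin{equation}\label{kink}
K(\bar\rho)\bar\rho''+\tfrac12K'(\bar\rho)\bar\rho'^2=F_j'(\bar\rho)-F_j'(\rho_\pm),\qquad \bar\rho(\pm\infty)=\rho_\pm,\quad\bar\rho(0)=\tfrac12(\rho_++\rho_-),
\end{equation}
has a unique solution $\bar\rho(t,y,Z)$. It is smooth in all its variables, converges exponentially with all its derivatives, and $\bar\rho'=\pa_Z\bar\rho$ does not vanish. Near $\Gamma(t)$ we denote by $z$ the signed distance, positive in $\Omega_+$, and by $y$ the projection on the interface. Let $\chi(z)$ be an even cut-off equal to $1$ near $z=0$.

\begin{theorem}{\bf (Sharp interface limit)}\label{thm:main0}
Let $(\rho^0,\phi^0)$ be an admissible flow on $[0,T]$. There exist a smooth function $\eta_1$ on $\Gamma$ and, for all small $\e>0$, solutions $(\rho^\e,\phi^\e)\in C^\infty([0,T]\times\T^d)$ of \eqref{EK} such that, with $R:=\bar\rho(t,y,z/\e+\eta_1)$,
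\begin{equation}\label{conv}
\big|\rho^\e-\rho^0-\chi\,(R-\rho_\pm)\big|+\Big|\nabla\phi^\e-\nabla\phi^0-\chi\Big(\frac jR-\frac j{\rho_\pm}\Big)n\Big|\le C\e\quad\text{in }\Omega_\pm(t),\quad t\in[0,T].
\end{equation}
In particular $(\rho^\e,\nabla\phi^\e)\to(\rho^0,\nabla\phi^0)$ in $L^\infty([0,T],L^p)$ with rate $\e^{1/p}$, for $1\le p<\infty$.
\end{theorem}

The limit flow is taken as given. Examples exist as soon as $F$ satisfies (H3) with $j=0$, since the common tangent then persists for small $j$. For instance, let $\Omega_-(t)$ be a ball of radius $\sigma(t+t_0)$ filled with fluid at rest, with $\sigma>0$ small. Near its boundary take $\phi^0_+=(t+t_0)f(|x|/(t+t_0))$, where $f$ solves an ODE which is regular because the interface is subsonic. Then extend the data to $\Omega_+$ in any way compatible with (H1), and solve for a short time. We do not treat rotational flows, interfaces on which $j$ vanishes, or initial data far from the layer profile.

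Theorem \ref{thm:main0} follows from a stability statement, which allows an open set of initial data for each $\e$.

\begin{theorem}\label{thm:main1}
Let $(\rho^0,\phi^0)$ be an admissible flow on $[0,T]$, let $N\ge2d+9$ be odd and let $M\ge4$. There exist $L,\e_0>0$ and a family $U^a=(\rho^a,\phi^a)$ of smooth functions satisfying \eqref{conv} with the following property. If $0<\e\le\e_0$, any smooth initial datum with $\|U(0)-U^a(0)\|_{H^N}\le\e^L$ generates a unique smooth solution $U=(\rho,\phi)$ of \eqref{EK} on $[0,T]$, and
\[
\sup_{t\in[0,T]}\|U(t)-U^a(t)\|_{H^{N-1}}\le\e^M.
\]
\end{theorem}

We now describe the proof. As in \cite{GX,dMS,ABC}, we construct approximate solutions of any order (Section \ref{sec:3}). We may then lose powers of $\e$ in the estimates of Section \ref{sec:4}, but every rate of exponential growth must be independent of $\e$. There are two obstacles.

The first is that \eqref{EK} is quasi-linear and dispersive, so that high derivatives must be controlled without any smoothing. We use the idea of \cite{BMM}: derivatives are measured by powers of the symbol $\sqrt{\rho K}|\xi|^2$ of the equation itself, so that the commutator with the equation cancels. In our problem the energy of \cite{BMM} would grow at the rate $1/\e$, which is the size of $\pa_t\rho$ and $\nabla^2\phi$ in the layer. We therefore take powers of the whole operator, written in a frame attached to the interface. The top order errors then contain only derivatives of the density \emph{along} the interface, which are bounded (Proposition \ref{prop:high}). We generate these powers by differentiating in time, a device also used in \cite{MS,RT}.

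The second obstacle is the linear estimate (Proposition \ref{prop:lin}). The natural energy is the Hessian of the Hamiltonian in the moving frame, as in \cite{BDDJ,Au}. As for the Allen-Cahn operator \cite{Ch,dMS}, it degenerates on the displacements $\eta$ of the interface. The profile of the layer changes with $j$, and this couples $\eta$ to the rest of the solution by terms of size $\e^{-1/2}$. We remove them by a non local correction of the energy, related to the good unknown of Alinhac \cite{Al}. Its construction is the main new step. It rests on the fact that the linearized potential jumps by $j[1/\rho]\eta$ across the layer. By (H2), its odd part then provides an extension of $\eta$ whose space and time derivatives are controlled by the energy.

\smallskip

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $t\in[0,T]$ and of $\e$, which is always assumed small. The norm and the scalar product of $L^2(\T^d)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$, and $\|\cdot\|_\Gamma$ is the norm of $L^2(\Gamma(t))$. We set $\|f\|_{1,\e}:=\|f\|+\e\|\nabla f\|$ and denote by $\|\cdot\|_{-1,\e}$ the dual norm. Repeated indices are summed.

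\section{Moving frame and two-scale functions}

\paragraph{The moving frame.}
The tangential gradient $\nabla_\tau\phi^0$ has no jump. Let $\gamma(t,\cdot):\Gamma(0)\to\Gamma(t)$ be the flow of $\sigma n+\nabla_\tau\phi^0$. For small $\delta$ the formula
\[
x=\gamma(t,y)+z\,n(t,y),\qquad y\in\Gamma(0),\quad|z|<3\delta,
\]
defines coordinates near $\Gamma(t)$. Let $\cC:=\{|z|<2\delta\}$, and take $\chi$ supported in $\cC$ and equal to $1$ for $|z|\le\delta$. We extend $z|_{\cC}$ to a smooth function with $\pm z\ge2\delta$ in $\Omega_\pm\setminus\cC$. Functions on $\Gamma$ are extended to $\cC$ independently of $z$. In $\cC$ we have $n=\nabla z$ and $\pa_z=n\cdot\nabla$, and we split a vector as $w=w_nn+w_\tau$.

Let $c$ be a smooth vector field equal to $\pa_t\gamma+z\pa_tn$ in $\cC$, to $\nabla\phi^0$ at distance at least $3\delta$ from $\Gamma$, and to a convex combination of the two in between. Set
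\[
X:=\pa_t+c\cdot\nabla,\qquad X^\dagger:=X+\dv c,\qquad\text{so that}\qquad\frac d{dt}\int ab=\int(X^\dagger a)b+aXb.
\]
In $\cC$, $X$ is the time derivative at fixed $(y,z)$. Hence $Xz=0$ and $[X,\pa_z]=0$ there. The relative velocity $v^0:=\nabla\phi^0-c$ has traces $(j/\rho_\pm)n$. By (H1) and (H3) we can fix $\delta$ so that
\begin{equation}\label{subsonic}
q^0:=g'(\rho^0)-|v^0|^2/\rho^0\ge c_0>0\qquad\text{in }\overline\Omega_\pm.
\end{equation}

\begin{definition}{\bf (Two-scale functions)}
We denote by $\cP$ the set of families $a=A(\e,t,x,z/\e)$, where $A(\e,t,x,Z)$ is smooth up to $\e=0$ and converges rapidly to smooth functions $A^\pm(\e,t,x)$ as $Z\to\pm\infty$. This means that every derivative of $A-A^\pm$ decays faster than any power of $Z$. The \emph{outer} and \emph{inner parts} of $a$ are
\[
a^\pm:=\lim_{\e\to0}a\ \text{ in }\Omega_\pm,\qquad a^\inn(t,y,Z):=\lim_{\e\to0}a|_{z=\e Z}.
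\]
We write $a\in\cP_0$ if one can take $A^\pm=0$, and we set
\[
\cP^1:=\{a\in\cP:\ \pa_Za^\inn=0\},\qquad\cP^{-1}:=\cP+\e^{-1}\cP_0.
\]
\end{definition}

The following facts are immediate.
\\[1mm]
$\bullet$ $\cP$ is an algebra, stable under composition with smooth functions, and $\cP_0$ is an ideal. Our densities stay in a compact subset of $(0,\infty)$, so this applies to $g(\rho)$, $K(\rho)$ and $1/\rho$.
\\[1mm]
$\bullet$ $X$, $\chi\nabla_\tau$ and $\e\nabla$ preserve $\cP$ and $\cP_0$. They act on inner parts as $X$, $\nabla_\tau$ and $n\pa_Z$.
\\[1mm]
$\bullet$ $a^\inn$ converges rapidly to $a^\pm|_\Gamma$, and
\begin{equation}\label{composite}
a=a^\pm+\chi\big(a^\inn(t,y,z/\e)-a^\pm|_\Gamma\big)+O(\e)\qquad\text{in }\Omega_\pm.
\end{equation}
$\bullet$ If $k\ge1$ and $\eta$ is smooth on $\Gamma$, composition with $x\mapsto x+\e^k\chi\eta n$ preserves the four classes. It changes $a^\inn(Z)$ into $a^\inn(Z+\eta)$ if $k=1$, and leaves it unchanged if $k\ge2$.

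\begin{lemma}\label{lem:P}
(i) If $b\in\cP_0$ and $b^\inn=0$, then $b\in\e\cP_0$. Consequently $\pa_t$ and $\nabla$ map $\cP^1$ to $\cP$, as well as $\cP$ to $\cP^{-1}$.
\\[1mm]
(ii) If $a\in\cP$, $a^\pm=0$ and $a^\inn=0$, then $a\in\e\cP$. If $f\in\cP^{-1}$, $f^\pm=0$ and $(\e f)^\inn=0$, then $f\in\e\cP^{-1}$.
\\[1mm]
(iii) Any smooth $a^\pm$ and $a^\inn$, with $a^\inn$ converging rapidly to $a^\pm|_\Gamma$, are the outer and inner parts of some $a\in\cP$. If $\varphi^+=\varphi^-$ on $\Gamma$ and $\psi$ converges rapidly to $\pa_z\varphi^\pm|_\Gamma$, there is $\varphi\in\cP^1$ with outer parts $\varphi^\pm$ and $(\pa_z\varphi)^\inn=\psi$.
\end{lemma}

\begin{proof}
(i) By Taylor's formula $b$ is represented by $\e B_1+zB_2$, with $B_1,B_2$ rapidly decaying in $Z$. It suffices to substitute $z=\e Z$.

(ii) Let $\vartheta(Z)$ be smooth, equal to $0$ for $Z\le-1$ and to $1$ for $Z\ge1$. Modulo $\e\cP+\cP_0$ we have $a=\vartheta A^+|_{\e=0}+(1-\vartheta)A^-|_{\e=0}$. If $a^\pm=0$, then $A^\pm|_{\e=0}$ vanishes for $\pm z\ge0$, so $\vartheta$ and $1-\vartheta$ may be replaced by compactly supported functions. Thus $a\in\e\cP+\cP_0$, and both claims follow from (i).

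(iii) Extend $a^\pm$ smoothly and set $\tilde a:=\vartheta a^++(1-\vartheta)a^-$. Define $\tilde\varphi\in\cP^1$ in the same way. Take $a:=\tilde a+\chi(a^\inn-\tilde a^\inn)$ and $\varphi:=\tilde\varphi+\e\chi\int_0^Z(\psi-(\pa_z\tilde\varphi)^\inn)$.
\end{proof}

\section{Linearization of the (EK)-system and approximate solutions}\label{sec:3}

For $U=(\rho,\phi)$ set $v:=\nabla\phi-c$. System \eqref{EK} reads $\cE(U)=0$, where
\begin{align*}
\cE_1(U)&:=X^\dagger\rho+\dv(\rho v),\\
\cE_2(U)&:=X\phi+\tfrac12|v|^2-\tfrac12|c|^2+g(\rho)-\e^2\big(K\Delta\rho+\tfrac12K'|\nabla\rho|^2\big).
\end{align*}
For $W=(r,\varphi)$, the linearized system $d\cE(U)W=f$ is
\begin{equation}\label{lin}
X^\dagger r+\dv(\rho w)=f_1,\qquad X\varphi+v\cdot w+\cA r=f_2,\qquad w:=\nabla\varphi+\frac{rv}\rho,
\end{equation}
where
\[
\cA r:=-\e^2\dv(K\nabla r)+qr,\qquad q:=g'(\rho)-\frac{|v|^2}\rho-\e^2\big(K'\Delta\rho+\tfrac12K''|\nabla\rho|^2\big).
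\]

We say that $U\in\cP\times\cP^1$ is a \emph{front} if its outer part is $U^0:=(\rho^0,\phi^0)$ and, for some smooth $\eta_1$,
\[
\rho^\inn=R:=\bar\rho(t,y,Z+\eta_1),\qquad(\pa_z\phi)^\inn=\sigma+j/R.
\]
By \eqref{composite} a front satisfies \eqref{conv}. Moreover $v,q\in\cP$, $q^\pm=q^0$ and, by the choice of $c$,
\begin{equation}\label{vin}
v^\inn=(j/R)\,n.
\end{equation}
The inner part of $\cA$ is $\cA_0:=-\pa_Z(K(R)\pa_Z\,\cdot)+q^\inn$.

\begin{lemma}\label{lem:A0}
We have $\cA_0R'=0$, and $\int f\cA_0f\,dZ\gtrsim\|f\|^2_{H^1(\R)}$ if $\int fR'\,dZ=0$. If $f(t,y,Z)$ is smooth, converges rapidly as $Z\to\pm\infty$ and satisfies $\int fR'\,dZ=0$, then $\cA_0r=f$ has a smooth, rapidly converging solution.
\end{lemma}

\begin{proof}
Differentiating \eqref{kink} gives $\cA_0R'=0$. Since $R'$ does not vanish, $0$ is the bottom of the spectrum and is simple. It is isolated because $q^\inn(\pm\infty)>0$, and the gap is uniform in $(t,y)$ by compactness. For the last claim, subtract from $r$ a smooth step with limits $(f/q^\inn)(\pm\infty)$. This leaves a Schwartz right hand side orthogonal to $R'$. The $L^2$ solution orthogonal to $R'$ is smooth in $(t,y)$. It is a Schwartz function, together with its derivatives, because $q^\inn$ is positive near infinity.
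\end{proof}

Set $\cR:=\cP^{-1}\times\cP$.

\begin{proposition}{\bf (Approximate solutions)}\label{prop:app}
For every $k\ge1$ there is a front $U$ with $\cE(U)\in\e^k\cR$.
\end{proposition}

\begin{proof}
Fronts exist by Lemma \ref{lem:P}-(iii). For any front, $\cE(U)\in\cR$ has zero outer part by \eqref{Euler}, and $(\e\cE_1)^\inn=\pa_Zj=0$. On $\Gamma$, \eqref{Euler} gives $X\phi^0-\frac12|c|^2=-F_j'(\rho_\pm)$, so $\cE_2^\inn=0$ by \eqref{kink}. Thus
\begin{equation}\label{res1}
\cE(U)\in\e\cR\qquad\text{for every front }U.
\end{equation}
Assume now that $\cE(U)=-\e^kf$ with $f\in\cR$ and $k\ge1$. We shall gain one power of $\e$.
\\[1mm]
{\bf Step 1: form of the correction.} We look for $W=(r,\varphi)\in\cP\times\cP^1$ and a smooth function $\eta$ on $\Gamma$, and we set
\[
U':=(U+\e^kW)\circ\Phi,\qquad\Phi:={\rm id}+\e^kS,\qquad S:=\chi\eta n.
\]
This is again a front. By the chain rule, $\cE(V\circ\Phi)\circ\Phi^{-1}$ is obtained from \eqref{EK} by replacing each $\pa\in\{\pa_t,\pa_i\}$ with $\pa+\e^k(\pa S\circ\Phi^{-1})\cdot\nabla$. Lemma \ref{lem:P}-(i) and Taylor's formula give
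\[
\cE(U')\circ\Phi^{-1}=\e^k\big(d\cE(U)W+\cD S-f\big)\quad\text{mod }\e^{2k}\cR,
\]
where $\cD S=d\cE(U)(S\cdot\nabla U)-S\cdot\nabla\cE(U)$. Explicitly, with $u:=\nabla\phi$,
\begin{align*}
\cD_1S&=\pa_tS\cdot\nabla\rho+\pa_iS\cdot\nabla(\rho u_i)+\pa_i(\rho\,\pa_iS\cdot u),\\
\cD_2S&=(XS+v_i\pa_iS)\cdot u-\e^2\big(K\pa_iS\cdot\nabla\pa_i\rho+K\pa_i(\pa_iS\cdot\nabla\rho)+K'\pa_i\rho\,\pa_iS\cdot\nabla\rho\big).
\end{align*}
By Lemma \ref{lem:P}-(ii) it is enough to cancel the outer and inner parts of $d\cE(U)W+\cD S-f\in\cR$.
\\[1mm]
{\bf Step 2: outer and inner equations.} In terms of $(\hat r,\hat\varphi):=W^\pm+S\cdot\nabla U^0$, the outer equations are
\begin{equation}\label{outer}
X^\dagger\hat r+\dv(\rho^0\hat w)=f_1^\pm,\qquad X\hat\varphi+v^0\cdot\hat w+q^0\hat r=f_2^\pm,\qquad\hat w:=\nabla\hat\varphi+\hat rv^0/\rho^0.
\end{equation}
Near $\Gamma$ we have $\pa_zS=0$ and $n\cdot\pa S=\pa\eta$ for $\pa\in\{\pa_t,\pa_i\}$. Together with \eqref{vin} this gives
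\[
(\e\cD_1S)^\inn=R'X\eta,\qquad(\cD_2S)^\inn=c\cdot XS+(j/R)X\eta.
\]
Let $\varphi_\Gamma:=\varphi^\inn$ and $\psi:=(\pa_z\varphi)^\inn$, and define
\begin{equation}\label{mmu}
m:=R(\psi+X\eta)+jr^\inn/R,\qquad\mu:=X\varphi_\Gamma+(c\cdot XS)|_\Gamma.
\end{equation}
Note that $\mu$ is independent of $Z$. The inner equations are
\begin{equation}\label{inner}
\pa_Zm=(\e f_1)^\inn,\qquad\cA_0r^\inn+\frac j{R^2}m+\mu=f_2^\inn.
\end{equation}
The first one gives $m=m_0(t,y)+\int_0^Z(\e f_1)^\inn$. Since $\int R'R^{-2}\,dZ=[\rho^0]/(\rho_+\rho_-)$, the solvability condition of Lemma \ref{lem:A0} for the second one is
\begin{equation}\label{solv}
m_0=-\nu\mu+k_0,\qquad\nu:=\rho_+\rho_-/j,
\end{equation}
where $k_0$ is a smooth function determined by $f$.
\\[1mm]
{\bf Step 3: matching.} We require, on $\Gamma$,
\begin{equation}\label{match}
\varphi^\pm=\varphi_\Gamma,\qquad m(\pm\infty)=\rho_\pm(\pa_z\varphi^\pm+X\eta)+jr^\pm/\rho_\pm.
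\end{equation}
The first condition reads $\hat\varphi_\pm=\varphi_\Gamma+\eta(\sigma+j/\rho_\pm)$. By (H2) it determines $\varphi_\Gamma$ and
\[
\eta=\frac{[\hat\varphi]}{j\,[1/\rho^0]}
\]
in terms of $\hat\varphi$. Modulo smooth multiples of $\eta$ and known functions, we have $\mu\equiv X\hat\varphi_\mp-(j/\rho_\mp)X\eta$. In the same sense, by \eqref{solv}, the second condition in \eqref{match} is
\[
\rho_\pm\hat w_n^\pm\equiv-\nu\mu-\rho_\pm X\eta\equiv-\nu X\hat\varphi_\mp.
\]
It is therefore equivalent to
\begin{equation}\label{bc}
\rho_\pm\hat w_n^\pm=-\nu X\hat\varphi_\mp+a_\pm[\hat\varphi]+k_\pm\qquad\text{on }\Gamma,
\end{equation}
with known smooth functions $a_\pm,k_\pm$.

By Lemma \ref{lem:sharp}, problem \eqref{outer}, \eqref{bc} has a smooth solution. It defines $\eta$, $\varphi_\Gamma$, $W^\pm$ and $\mu$. We obtain $m$ from \eqref{solv}, then $r^\inn$ from \eqref{inner}, and $\psi$ from \eqref{mmu}. By \eqref{match}, the trace of the second outer equation is
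\[
q^0r^\pm+j\rho_\pm^{-2}m(\pm\infty)+\mu=f_2^\pm.
\]
Letting $Z\to\pm\infty$ in \eqref{inner} we deduce $r^\inn(\pm\infty)=r^\pm|_\Gamma$, and then $\psi(\pm\infty)=\pa_z\varphi^\pm|_\Gamma$. Lemma \ref{lem:P}-(iii) provides $W$.
\end{proof}

\section{Stability}\label{sec:4}

We shall deduce Theorem \ref{thm:main1} from the next two results. Implicit constants may depend on the front, but the exponents of $\e$ do not.

\begin{proposition}{\bf (Linear estimate)}\label{prop:lin}
Let $U$ be a front. Any smooth solution $W$ of \eqref{lin} on $[0,t]\subset[0,T]$ satisfies
\[
\|W(t)\|_{H^1}\lesssim\e^{-2}\Big(\|W(0)\|_{H^1}+\int_0^t\|f\|_{H^1}\,d\tau\Big).
\]
\end{proposition}

\begin{proposition}{\bf (High order estimate)}\label{prop:high}
Let $N=2k+1\ge2d+9$. There is $p=p(N)\ge N$ with the following property. Let $U^a$ be a front and $U$ a smooth solution of \eqref{EK} on $[0,T_*]\subset[0,T]$ such that
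\[
\|U(0)-U^a(0)\|_{H^N}\le1,\qquad\sup_{[0,T_*]}\|U-U^a\|_{H^{N-1}}\le\e^4.
\]
Then $\sup_{[0,T_*]}\|U\|_{H^N}\lesssim\e^{-p}$.
\end{proposition}

Both proofs use the quadratic form
\[
h(W):=\int\rho|w|^2+\la\cA r,r\ra
\]
and its polarization $h(\cdot,\cdot)$. Write $((\nabla c)w)_i:=w_l\pa_ic_l$ and set
\[
e:=X(v/\rho)-(\dv c)\,v/\rho+(\nabla c)\,v/\rho,\qquad\dot\cA:=X\cA-\cA X^\dagger.
\]
The operator $\dot\cA$ is symmetric and contains no time derivative. More precisely $\dot\cA=-\e^2\dv(B\nabla\,\cdot)+q_1$, with
\begin{equation}\label{Adot}
B=(XK-K\dv c)\,{\rm Id}-K(\nabla c+\nabla c^T),\qquad q_1=Xq-\cA(\dv c).
\end{equation}

\begin{lemma}
For any smooth $U$ with $\rho>0$, the smooth solutions of \eqref{lin} satisfy
\begin{equation}\label{ident}
\frac d{dt}h(W)=2h(W,f)+\int\Big((X^\dagger\rho)|w|^2-2\rho\,w\cdot(\nabla c)w+2\rho r\,e\cdot w\Big)+\la\dot\cA r,r\ra.
\end{equation}
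\end{lemma}

\begin{proof}
We have $Xw=\nabla X\varphi+(X^\dagger r)v/\rho-(\nabla c)w+re$ and $\frac d{dt}\la\cA r,r\ra=2\la\cA r,X^\dagger r\ra+\la\dot\cA r,r\ra$. By \eqref{lin}, the terms containing $X\varphi$ or $X^\dagger r$ add up to twice
\[
\int\rho w\cdot\nabla X\varphi+(v\cdot w+\cA r)X^\dagger r=\int\rho w\cdot\nabla f_2+(v\cdot w+\cA r)f_1=h(W,f).\qedhere
\]
\end{proof}

\subsection{Splitting off the displacement of the interface}

In this and the next two subsections $U$ is a front and $W$ solves \eqref{lin}. Let $\cL$ be the set of elements of $\e^{-1}\cP_0$ supported in ${\rm supp}\,\chi$. For $\ell\in\cL$ we have $\int|\ell|\,dz\lesssim1$ and $\int\ell^2dz\lesssim\e^{-1}$. By Lemma \ref{lem:P}-(i),
\begin{equation}\label{gain}
\ell\in\cL,\quad a\in\cP,\quad a^\inn=0\qquad\Longrightarrow\qquad a\ell\in\e\cL.
\end{equation}
For the same reason, since $\cA_0R'=0$,
\[
\zeta:=\e^{-1}\chi(z)R'(t,y,z/\e)\in\cL\qquad\text{satisfies}\qquad\cA\zeta\in\e\cL.
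\]
We decompose
\[
r=\eta(t,y)\zeta+r^\perp,\qquad\eta:=\frac{\int r\zeta\,dz}{\int\zeta^2dz},
\]
and we define
\[
\cN^2:=\|w\|^2+\|r^\perp\|_{1,\e}^2+\|\eta\|_\Gamma^2+\e\|\nabla\eta\|_\Gamma^2.
\]
The formula for $\eta$ gives
\begin{equation}\label{eta}
\|\eta\|_\Gamma\lesssim\sqrt\e\|r\|,\qquad\|\nabla\eta\|_\Gamma\lesssim\sqrt\e\big(\|\nabla_\tau r\|_{L^2(\cC)}+\|r\|\big).
\end{equation}
It follows that
\begin{equation}\label{compare}
\cN\lesssim\|W\|_{H^1},\qquad\|r\|_{H^1}+\|\nabla\varphi\|\lesssim\e^{-3/2}\cN.
\end{equation}

Let $\mathcal B$ be one of the operators $\cA,\dot\cA$, and let $B$ be its principal matrix. For $\ell\in\cL$ and $s\in H^1$,
\begin{equation}\label{commute}
\la\mathcal B(\eta\ell),s\ra=\int\eta s\,\mathcal B\ell+\e^2\int B\nabla\eta\cdot(\ell\nabla s-s\nabla\ell).
\end{equation}
The last term is $O(\cN\|s\|_{1,\e})$. If $s=\eta\tilde\ell$ with $\tilde\ell\in\cL$, it equals
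\[
\e^2\int\ell\tilde\ell\,B\nabla\eta\cdot\nabla\eta+\e^2\int\eta\,B\nabla\eta\cdot(\ell\nabla\tilde\ell-\tilde\ell\nabla\ell).
\]
This is $O(\cN^2)$ when $\tilde\ell=\ell$. It is also $O(\cN^2)$ for every $\tilde\ell$ when $\mathcal B=\cA$, because $B\nabla\eta=K\nabla\eta$ is then tangential.

\begin{lemma}{\bf (Coercivity)}\label{lem:coer}
There is $C>0$ such that
\[
C^{-1}\cN^2-C\|\eta\|_\Gamma^2\le h(W)\le C\cN^2,\qquad\|\cA r\|_{-1,\e}\le C\cN.
\]
\end{lemma}

\begin{proof}
The two upper bounds follow from \eqref{commute} with $\ell=\zeta$ and from $\cA\zeta\in\e\cL$. For the lower bound, note that $q\ge c_0/2$ where $|z|\ge\sqrt\e$, by \eqref{subsonic} and \eqref{composite}. In $\cC$ we have $dx=J\,dz\,dy$ with $J$ smooth and positive. For fixed $y$ consider
\[
a(s):=\int_{-2\delta}^{2\delta}\big(\e^2K|\pa_zs|^2+qs^2\big)J\,dz.
\]
We claim that $a(s)\gtrsim\int(\e^2|\pa_zs|^2+s^2)\,dz$ if $\int s\zeta\,dz=0$. Take $\chi_1^2+\chi_2^2=1$ with $\chi_1$ supported in $|z|\le2\sqrt\e$, $\chi_2$ supported in $|z|\ge\sqrt\e$, and $|\chi_i'|\lesssim\e^{-1/2}$. Then
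\[
a(s)=a(\chi_1s)+a(\chi_2s)+O(\e)\int s^2dz.
\]
The form is coercive on $\chi_2s$. On the support of $\chi_1$, the coefficients $K,q,J$ differ from their inner parts by $O(\sqrt\e)$. Moreover $\int\chi_1s\zeta\,dz=O(\e^\infty)\|s\|_{L^2_z}$. Thus Lemma \ref{lem:A0} applies to $\chi_1s$, and the claim follows.

Next, $a(\zeta,s)=\int sb\,dz$ with $b=-\e^2\pa_z(JK\pa_z\zeta)+Jq\zeta\in\e\cL$. Hence $a(\zeta)=O(1)$ and
\[
a(r)\ge C^{-1}\int\big(\e^2|\pa_zr^\perp|^2+|r^\perp|^2\big)dz-C\eta^2.
\]
We integrate in $y$, and add the contribution of $\T^d\setminus\cC$ and the positive term $\e^2\int_\cC K|\nabla_\tau r|^2$. By \eqref{eta}, the latter gives the control of $\e\|\nabla\eta\|_\Gamma^2$, and then of $\e^2\|\nabla_\tau r^\perp\|^2_{L^2(\cC)}$.
\end{proof}

By \eqref{lin} and Lemma \ref{lem:coer},
\begin{equation}\label{Xphi}
\|X\varphi\|_{-1,\e}\lesssim\cN+\|f\|.
\end{equation}
We denote by ${\rm Err}$ any quantity bounded by $C\big(\cN^2+\e^{-1/2}\cN\|f\|_{H^1}\big)$.

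\begin{lemma}\label{lem:dh}
There are $\ell_1,\ell_2\in\cL$, depending only on the front, such that
\begin{equation}\label{dh}
\frac d{dt}h(W)=\int\eta\,\ell_1X\varphi+\int\eta\,\ell_2\,\rho w_n+{\rm Err}.
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{ident}, $h(W,f)$ and the terms quadratic in $w$ are of type ${\rm Err}$. In $\cC$ we have $Xn+(\nabla c)n=\nabla Xz=0$, so \eqref{vin} implies $e_\tau^\inn=0$. By \eqref{gain},
\[
\int\rho r\,e\cdot w=\int\eta\,\zeta e_n\,\rho w_n+{\rm Err}.
\]
Let $\dot\zeta:=X^\dagger\zeta\in\cL$. Then $\dot\cA\zeta+\cA\dot\zeta=X(\cA\zeta)\in\e\cL$. Formula \eqref{commute} gives
\[
\la\dot\cA(\eta\zeta),s\ra=-\la\cA(\eta\dot\zeta),s\ra+{\rm Err}\quad\text{for }s=r^\perp\text{ and }s=\eta\zeta,\qquad\la\cA(\eta\zeta),\eta\dot\zeta\ra={\rm Err}.
\]
Also $\la\dot\cA r^\perp,r^\perp\ra={\rm Err}$, since $B,q_1\in\cP$. Therefore
\[
\la\dot\cA r,r\ra=-2\la\cA r,\eta\dot\zeta\ra+{\rm Err}=2\int\eta\dot\zeta\,(X\varphi+v_nw_n)+{\rm Err},
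\]
where we used \eqref{lin} and $\dot\zeta v_\tau\in\e\cL$. Take $\ell_1:=2\dot\zeta$ and $\ell_2:=2\zeta e_n+2\dot\zeta v_n/\rho$.
\end{proof}

\subsection{Extension of the displacement}

A direct bound of the two integrals in \eqref{dh} loses $\e^{-1/2}$. We shall write them as time derivatives, up to ${\rm Err}$, by means of the following function.

\begin{lemma}\label{lem:Y}
There is $Y\in H^1_0(\cC)\cap H^2(\cC)$, smooth in time and depending linearly on $W(t)$, such that, for each $\ell\in\cL$,
\begin{equation}\label{Y}
\|Y\|_{H^1}+\e\|Y\|_{H^2(\cC)}+\|\ell(Y-\eta)\|_{1,\e}\lesssim\cN,\qquad\|XY\|\lesssim\cN+\|f\|.
\end{equation}
\end{lemma}

\begin{proof}
We identify $\cC$ with $\Gamma(0)\times(-2\delta,2\delta)$ and use the product metric, which does not depend on time. All norms are taken in $\cC$. Let $\theta:=j/R(t,y,z/\e)$. Since $\nabla\varphi=w-rv/\rho$, \eqref{vin} and \eqref{gain} give
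\begin{equation}\label{gradphi}
\|\nabla_\tau\varphi\|+\|\pa_z(\varphi-\eta\theta)\|\lesssim\cN.
\end{equation}
Set $\varphi_o(y,z):=\varphi(y,z)-\varphi(y,-z)$, and define $\theta_o$ in the same way. The function $\omega:=\varphi_o-\eta\theta_o$ vanishes at $z=0$. By \eqref{gradphi} and Hardy's inequality,
\begin{equation}\label{omega}
\|\pa_z\omega\|+\|\omega/z\|+\|\varphi_o\|\lesssim\cN.
\end{equation}
By (H2) and the strict monotonicity of $R$ we have $|\theta_o|\gtrsim\min(1,|z|/\e)$. The Poincar\'e inequality in $|z|\le2\e$ then yields
\begin{equation}\label{poinc}
\|s\|\lesssim\e\|\pa_zs\|+\|\theta_os\|,\qquad s\in H^1(\cC).
\end{equation}
We define $Y$ as the minimizer in $H^1_0(\cC)$ of $\e^2\|\nabla Y\|^2+\|\theta_oY-\chi\varphi_o\|^2$, that is
\begin{equation}\label{eqY}
(-\e^2\Delta+\theta_o^2)Y=\chi\theta_o\varphi_o.
\end{equation}

To estimate it, let $\chi_0(z/\e)$ be a cut-off equal to $1$ for $|z|\le\e$ and supported in $|z|\le2\e$. Put
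\[
Y_0:=\chi_0\eta+(1-\chi_0)\frac{\varphi_o}{\theta_o}=\eta+(1-\chi_0)\frac\omega{\theta_o}.
\]
The first expression gives $\|Y_0\|+\|\nabla_yY_0\|\lesssim\cN$, because $\|\chi_0\nabla\eta\|\lesssim\sqrt\e\|\nabla\eta\|_\Gamma$. The second gives $\|\pa_zY_0\|\lesssim\cN$, by \eqref{omega} and $|\pa_z((1-\chi_0)/\theta_o)|\lesssim1/|z|$. Moreover $\|\theta_oY_0-\varphi_o\|=\|\chi_0\omega\|\lesssim\e\cN$. Comparing $Y$ with $\chi Y_0$ we get
\[
\e\|\nabla Y\|+\|\theta_oY-\chi\varphi_o\|\lesssim\e\cN.
\]
Equation \eqref{eqY} now gives $\e\|\Delta Y\|\lesssim\cN$, hence the $H^2$ bound. Inequality \eqref{poinc} gives $\|Y-\chi Y_0\|\lesssim\e\cN$.

For $\ell\in\cL$ we have $|\ell|\lesssim\min(\e^{-1},|z|^{-1})$. Writing
\[
Y-\eta=(Y-\chi Y_0)+\chi(Y_0-\eta)+(\chi-1)\eta
\]
and using \eqref{omega}, we obtain $\|\ell(Y-\eta)\|\lesssim\cN$. The same bound holds with $\e\nabla\ell\in\cL$ in place of $\ell$. Also $\e\|\ell\nabla(Y-\eta)\|\lesssim\|\nabla Y\|+\sqrt\e\|\nabla\eta\|_\Gamma$. This proves the first part of \eqref{Y}.

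Finally we apply $X$ to \eqref{eqY}:
\[
(-\e^2\Delta+\theta_o^2)XY=\chi\theta_o(X\varphi)_o+\chi\varphi_oX\theta_o-2Y\theta_oX\theta_o.
\]
The reflection $z\mapsto-z$ and the multiplication by $\chi\theta_o$ are uniformly bounded for $\|\cdot\|_{1,\e}$, and $X\theta_o$ is bounded. We test with $XY$ and conclude by \eqref{Xphi} and \eqref{poinc}.
\end{proof}

Since $\sup_z\|Y(\cdot,z)\|^2_{L^2_y}\lesssim\|Y\|\|\pa_zY\|$, we deduce that
\begin{equation}\label{trace}
\int|\ell|\,Y^2\lesssim\|Y\|\cN\quad(\ell\in\cL),\qquad\|\eta\|_\Gamma^2\lesssim\e\|\eta\zeta\|^2\lesssim\|Y\|\cN+\e\cN^2.
\end{equation}

\subsection{Energy estimate for the linearized system}

\begin{proof}[{\bf Proof of Proposition \ref{prop:lin}}]
Call a quantity \emph{removable} if it has the form $\frac d{dt}G+{\rm Err}$ with $|G|\lesssim\|Y\|\cN$. We first claim that, if $\alpha$ is supported in ${\rm supp}\,\chi$ and $\alpha,X\alpha$ are bounded, then
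\begin{equation}\label{remov}
\int\alpha Y\,X^\dagger r\qquad\text{and}\qquad\int\alpha Y\,X\pa_z\varphi\qquad\text{are removable.}
\end{equation}
By \eqref{Y}, both $s=r$ and $s=\pa_z\varphi=w_n-rv_n/\rho$ have the form $s=\ell Y+s^\sharp$, with $\ell\in\cL$ and $\|s^\sharp\|_{L^2(\cC)}\lesssim\cN$. We compute
\[
\int\alpha Y\,Xs=\frac d{dt}\int\Big(\alpha Ys^\sharp+\frac12\alpha\ell Y^2\Big)-\int X^\dagger(\alpha Y)\,s^\sharp+\int\Big(\alpha X\ell-\frac12X^\dagger(\alpha\ell)\Big)Y^2.
\]
This is removable by \eqref{Y} and \eqref{trace}. Since also $\int\alpha Yr\dv c={\rm Err}$, \eqref{remov} follows.

For $i=1,2$ let $\alpha_i:=\chi\int_{-2\delta}^z\ell_i\,dz$. The functions $\alpha_i$, $X\alpha_i$, $\nabla\alpha_i-\ell_in$ and $\e\nabla(\pa_z\alpha_i-\ell_i)$ are bounded. By \eqref{Y} and \eqref{lin},
\[
\int\eta\,\ell_2\,\rho w_n=\int\nabla(\alpha_2Y)\cdot\rho w+{\rm Err}=\int\alpha_2Y\,X^\dagger r+{\rm Err}.
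\]
Again by \eqref{Y}, including the $H^2$ bound, we have $\|\eta\ell_1-\dv(\alpha_1Yn)\|_{1,\e}\lesssim\cN$. Thus \eqref{Xphi} and $[X,\pa_z]=0$ give
\[
\int\eta\,\ell_1X\varphi=\int\dv(\alpha_1Yn)\,X\varphi+{\rm Err}=-\int\alpha_1Y\,X\pa_z\varphi+{\rm Err}.
\]
By Lemma \ref{lem:dh} and \eqref{remov}, $\frac d{dt}(h(W)-G)={\rm Err}$ for some $G$ with $|G|\lesssim\|Y\|\cN$. Define
\[
\tilde h:=h(W)-G+C_1\|Y\|^2.
\]
If $C_1$ is large and $\e$ is small, Lemma \ref{lem:coer} and \eqref{trace} show that $\cN^2\lesssim\tilde h\lesssim\cN^2$. By \eqref{Y}, $\frac d{dt}\|Y\|^2={\rm Err}$. Hence $\frac d{dt}\tilde h\lesssim\tilde h+\e^{-1/2}\tilde h^{1/2}\|f\|_{H^1}$, and Gronwall's lemma gives
\[
\cN(t)\lesssim\cN(0)+\e^{-1/2}\int_0^t\|f\|_{H^1}\,d\tau.
\]
By \eqref{compare} it only remains to bound the mean of $\varphi$. This follows from $\frac d{dt}\int\varphi=\int(X\varphi-c\cdot\nabla\varphi)$ and \eqref{Xphi}.
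\end{proof}

\subsection{Modified energy at high order}

\begin{proof}[{\bf Proof of Proposition \ref{prop:high}}]
We denote by $O_*$ any quantity bounded by $C\e^{-p'}$, with $p'$ depending only on $N$. By assumption $\|U\|_{H^{N-1}}=O_*$, and $\rho$ stays in a fixed compact subset of $(0,\infty)$. The essential uniform bound is
\begin{equation}\label{Xrho}
\|X\rho\|_{L^\infty}\lesssim1.
\end{equation}
Indeed $X\rho=c\cdot\nabla\rho-\dv(\rho\nabla\phi)$ differs by $O(\e^{-1}\|U-U^a\|_{C^2})$ from $X\rho^a-\cE_1(U^a)$, which is bounded by \eqref{res1}.

Set $V:=(\e\rho,\phi)$, $U_l:=X^lU$ and $V_l:=X^lV$. System \eqref{EK} has the form
\begin{equation}\label{XV}
XV=\e\cM\Delta V+\mathcal Q,\qquad\cM:=\begin{pmatrix}0&-\rho\\K(\rho)&0\end{pmatrix},
\end{equation}
where $\mathcal Q$ is a polynomial of degree two in $\nabla U$, with coefficients smooth in $(\e,t,x,\rho)$. By induction,
\begin{equation}\label{Vl}
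V_l=(\e\cM)^l\Delta^lV+\mathcal Q_l,
\end{equation}
where each monomial of $\mathcal Q_l$ carries at most $2l$ space derivatives of $U$, and each factor at most $2l-1$. Our modified energy is $h(U_k)$, with coefficients evaluated at the solution $U$. Since $\cM^2=-\rho K\,{\rm Id}$, its principal weight is a power of $\sqrt{\rho K}|\xi|^2$, as in \cite{BMM}.

We use the following rule. A monomial with at most $N+2$ derivatives in all, and at most $N-1$ on each factor, is $O_*$ in $L^2$. Indeed all its factors but one carry at most $(N+2)/2$ derivatives, and are $O_*$ in $L^\infty$. Let $D:=\|\nabla V_k\|$. The rule and \eqref{Vl} give $\|V_k\|=O_*$ and $\|V_k-\e\cM\Delta V_{k-1}\|_{H^1}=O_*$. As $\cM^{-1}$ is bounded,
\begin{equation}\label{ell}
\e\|\nabla^3V_{k-1}\|+\e^k\|V\|_{H^N}\lesssim D+O_*.
\end{equation}
Moreover $h(U_k)=\int\big(\rho|\nabla X^k\phi|^2+\e^2K|\nabla X^k\rho|^2\big)+O_*(1+D)$, so that
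\begin{equation}\label{hD}
D^2\lesssim h(U_k)+O_*.
\end{equation}

We apply $X^k$ to \eqref{XV}. The terms containing $U_k$ form the linearized operator, so $d\cE(U)U_k=f$ with
\[
(\e f_1,f_2)=k\e\big((X\cM)\Delta+\cM[X,\Delta]\big)V_{k-1}+\mathcal S.
\]
Here $\mathcal S$ involves only $U_{k-1}$, $\nabla U_{k-1}$, and $\nabla^iU_l$ with $i\le2$ and $l\le k-2$. By \eqref{Vl}, its monomials carry at most $N+1$ derivatives, and at most $N-2$ on each factor. Hence $\|\mathcal S\|_{H^1}=O_*$. The commutator $[X,\Delta]$ is a second order operator independent of $\e$. By \eqref{Xrho} and \eqref{ell},
\[
\|f\|=O_*,\qquad\|\nabla(\e f_1,f_2)\|\lesssim\e\|\nabla^3V_{k-1}\|+O_*\lesssim D+O_*.
\]
We insert this in \eqref{ident}. By \eqref{Xrho} and \eqref{Adot}, the top order coefficients $X^\dagger\rho$ and $B$ are bounded. The coefficients $v,q,e,q_1$ are $O_*$ in $L^\infty$, and each of them multiplies an undifferentiated component of $U_k$ or $f$. Thus
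\[
\frac d{dt}h(U_k)\lesssim D^2+O_*\lesssim h(U_k)+O_*.
\]
Since $h(U_k)=O_*$ at $t=0$, the result follows from Gronwall's lemma, \eqref{hD} and \eqref{ell}.
\end{proof}

\subsection{Continuation argument}

For fixed $\e$ we use \cite[Theorem 1.1]{BMM}. It states that, if $s>s_0+2$ and $s_0>d/2$, any datum in $H^s\times H^s$ with positive density generates a unique solution of \eqref{EK} in $C^0([0,T_0],H^s)\cap C^1([0,T_0],H^{s-2})$. The time $T_0$ depends on the datum only through its $H^{s_0+2}$ norm and the minimum of the density. Hence a smooth solution can be continued as long as its $H^{N-1}$ norm is bounded and its density is bounded below.

\begin{proof}[{\bf Proof of Theorem \ref{thm:main1}}]
Let $p$ be given by Proposition \ref{prop:high}, and choose an integer $L$ with
\[
\frac{L-2}{N-1}-p\ge M+1.
\]
By Proposition \ref{prop:app} there is a front $U^a$ with $\|\cE(U^a)\|_{H^1}\lesssim\e^L$. Let $U$ be the local smooth solution and $W:=U-U^a$. Suppose that $\|W\|_{H^{N-1}}\le\e^M$ on $[0,T_*]\subset[0,T]$.

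By Taylor's formula, $d\cE(U^a)W=-\cE(U^a)-Q(W)$, where $Q$ is quadratic in $(W,\nabla W,\nabla^2W)$. Its coefficients are bounded and their gradients are $O(\e^{-1})$. By interpolation,
\[
\|Q(W)\|_{H^1}\lesssim\e^{-1}\|W\|_{H^{d+4}}^2\lesssim\e^{-1}\|W\|_{H^1}\|W\|_{H^{2d+7}}\lesssim\e^3\|W\|_{H^1}.
\]
Proposition \ref{prop:lin} gives $\sup\|W\|_{H^1}\lesssim\e^{L-2}+\e\sup\|W\|_{H^1}$ on $[0,T_*]$, hence $\|W\|_{H^1}\lesssim\e^{L-2}$. Proposition \ref{prop:high} gives $\|W\|_{H^N}\lesssim\e^{-p}$. Therefore
\[
\|W\|_{H^{N-1}}\lesssim\|W\|_{H^1}^{\frac1{N-1}}\|W\|_{H^N}^{\frac{N-2}{N-1}}\lesssim\e^{M+1}\qquad\text{on }[0,T_*].
\]
The constants do not depend on $T_*$, so for small $\e$ this improves the assumed bound. By continuity and the continuation criterion, $U$ exists on $[0,T]$ and satisfies $\|W\|_{H^{N-1}}\le\e^M$ there.
\end{proof}

Theorem \ref{thm:main0} follows by taking $U(0)=U^a(0)$ and using the Sobolev embedding.

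\appendix

\section{The linearized sharp interface problem}

\begin{lemma}\label{lem:sharp}
For any $f_1^\pm,f_2^\pm$ smooth in $\overline\Omega_\pm$ and any $a_\pm,k_\pm$ smooth on $\Gamma$, problem \eqref{outer}, \eqref{bc} has a solution on $[0,T]$ which is smooth in $\overline\Omega_\pm$. No initial condition is imposed.
\end{lemma}

\begin{proof}
We drop the hats and the superscript $0$.
\\[1mm]
{\bf Step 1: weak form.} Let $\kappa:=1/g'(\rho)$ and $\mathsf A:=\rho\,{\rm Id}-\kappa\,v\otimes v$, which is positive definite by \eqref{subsonic}. The second equation in \eqref{outer} gives
\[
r=\kappa(f_2-X\varphi-v\cdot\nabla\varphi),\qquad\rho w=\mathsf A\nabla\varphi-\kappa vX\varphi+\kappa f_2v.
\]
We use the flow of $c$ to fix the domains, so that $X$ becomes $\pa_t$. Let $\cV:=H^1(\Omega_+)\times H^1(\Omega_-)$. Testing the first equation with $u\in\cV$ and using \eqref{bc}, we obtain the equivalent problem
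\begin{equation}\label{weak}
\int\kappa\,u\,X^2\varphi+b(X\varphi,u)+\int\mathsf A\nabla\varphi\cdot\nabla u+l(\varphi,u)=\Lambda(u).
\end{equation}
Here $\Lambda\in C^\infty([0,T],\cV')$ and
\[
b(s,u):=\int\kappa v\cdot(u\nabla s-s\nabla u)+\int_\Gamma\nu(s_+u_--s_-u_+)+\int(X^\dagger\kappa)su.
\]
The form $l(s,u)$ is a sum of integrals, with smooth coefficients, of $u\,\pa_is$ over $\Omega_\pm$ and of products of traces of $s$ and $u$ over $\Gamma$. Note that $|b(s,s)|\lesssim\|s\|^2$.

Call a bilinear form \emph{of first order} if it is the sum of two forms, smooth in time, which are bounded on $\cV\times L^2$ and on $L^2\times\cV$ respectively. Both $b$ and $l$ are of first order, because, for instance,
\[
\int_\Gamma a\,s_+u_-\,dy=-\int_{z>0}\pa_z\big(\chi a\,s(y,z)u(y,-z)\big)\,dz\,dy.
\]
If $l_2$ is bounded on $L^2\times\cV$, then $l_2(s,\pa_ts)=\frac d{dt}l_2(s,s)-l_2(\pa_ts,s)-(\pa_tl_2)(s,s)$. Hence every form of first order satisfies
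\begin{equation}\label{first}
l(s,\pa_ts)=\frac d{dt}O\big(\|s\|\|s\|_\cV\big)+O\big(\|s\|_\cV^2+\|\pa_ts\|^2\big).
\end{equation}
{\bf Step 2: existence and time regularity.} Extend the coefficients to $[-1,T]$, keeping the positivity of $\kappa,\mathsf A$ and the form of $b,l$. Extend $\Lambda$ so that it vanishes near $t=-1$. Consider the Galerkin approximations of \eqref{weak} which vanish near $t=-1$.

The derivative $\varphi_i:=\pa_t^i\varphi$ solves an equation of the type \eqref{weak}. In it, $b$ is modified by a form bounded on $L^2\times L^2$, and $l$ by a form of first order. The right hand side $\Lambda_i$ satisfies
\[
\|\Lambda_i\|_{\cV'}\lesssim1+\sum_{i'<i}\|\varphi_{i'}\|_\cV,\qquad\|\pa_t\Lambda_i\|_{\cV'}\lesssim1+\sum_{i'\le i}\|\varphi_{i'}\|_\cV.
\]
We test with $\varphi_{i+1}$, write $\Lambda_i(\varphi_{i+1})=\frac d{dt}\Lambda_i(\varphi_i)-(\pa_t\Lambda_i)(\varphi_i)$, and use \eqref{first}. After adding a large multiple of $\|\varphi_i\|^2$ to the energy, Gronwall's lemma and induction on $i$ bound $\|\varphi_{i+1}\|+\|\varphi_i\|_\cV$, uniformly in the approximation. In the limit we obtain a solution $\varphi\in C^\infty([0,T],\cV)$.
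\\[1mm]
{\bf Step 3: space regularity.} At fixed time, $\varphi_i$ solves in each of $\Omega_\pm$ a Neumann problem for $\dv(\mathsf A\nabla\,\cdot)$. For $i'\ge i$, the interior data contain at most one space derivative of $\varphi_{i'}$, and the boundary data only its traces. For $i'<i$ they contain at most one more derivative. Suppose that all the $\varphi_i$ are bounded in $H^s(\Omega_\pm)$, with $s\ge1$. Elliptic regularity and induction on $i$ show that they are all bounded in $H^{s+1}(\Omega_\pm)$. Thus $\varphi$ is smooth on each side, and so is $r$.
\end{proof}

\end{document}
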